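# $L_1[0,1]$ and every separable Radon–Nikodým space can be renormed to have the fixed point property

Claude

*Autonomous unpublished manuscript*

**Abstract.** Dowling and Lennard proved that no nonreflexive subspace of $L_1[0,1]$ has the fixed point property. We determine exactly which equivalent rearrangement invariant norms their theorem extends to. We then give such norms, arbitrarily close to the usual one, for which the whole of $L_1[0,1]$ has the fixed point property. The same method produces an equivalent norm with the fixed point property on every separable Banach space with the Radon–Nikodým property, and on every separable Banach lattice not containing $c_0$.

## Introduction

We first extend the theorem of Dowling and Lennard [D-L] to its exact range among equivalent rearrangement invariant norms on $L_1[0,1]$. All nonreflexive subspaces fail the fixed point property (FPP) if and only if $\|\cdot\|_\infty$ attains its maximum on the dual unit ball (Theorem 2.2). Sufficiency follows their argument; the new point is necessity. We next construct, for each $\delta>0$, a $(1+\delta)$-equivalent norm on $L_1[0,1]$ with the FPP (Theorem 3.3). So both their theorem and Alspach's example [A] are destroyed by an arbitrarily small change of norm. Finally we renorm all separable Radon–Nikodým spaces and all separable lattices without $c_0$ (Theorem 5.2).

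The first nonreflexive space with the FPP was Lin's renorming of $\ell_1$ [L2]. Hernández-Linares and Japón renormed certain subspaces of $L_1$ under a hypothesis of compactness in measure [H-J1], and all of $L_1$ for affine mappings only [H-J2]. Domínguez Benavides [D] renormed all reflexive spaces, and the recent preprint [O] shows that these need no renorming. Domínguez Benavides, Japón and Lin [D-J-L] have found nonreflexive variable Lebesgue spaces with the FPP, and Barroso [Ba] has renormed $c_0$. As far as we know, the renorming problem was open for $L_1[0,1]$, and also for separable dual spaces in general.

Our arguments use Browder's approximating curve [Br] in the manner of Reich [R], Lin's weights [L2], and Maurey's metric convexity of approximate fixed points [M]. Splitting a midpoint by projections goes back to [M] and [L1].

## Preliminaries

Scalars are real and subspaces are closed. Throughout, $C$ is a nonempty closed bounded convex set and $T:C\to C$ is nonexpansive. A space has the FPP if every such $T$ has a fixed point. A sequence $(w_n)$ in $C$ is an *approximate fixed point sequence* (afps) if $\|Tw_n-w_n\|\to0$.

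Fix a free ultrafilter $\mathcal U$ on $\mathbf N$. We write $\lim_n$ for the limit along $\mathcal U$, and $\lim_{m,n}$ for $\lim_m\lim_n$. Arrows and $o(1)$ refer to ordinary limits.

A *gauge* on a Banach space $E$ is a continuous sublinear map $p:E\to[0,\infty)$. A bounded double sequence $(v_{mn})$ is *flat* for $p$ if, for every $h\in E$,
$$\lim_{m,n}p(v_{mn}+th)^2\le\lim_{m,n}p(v_{mn})^2+o(t)\qquad(t\downarrow0).$$
This is automatic if $\lim_{m,n}p(v_{mn})=0$.

## 1. The approximating curve

Suppose that the norm of $X$ has the form
$$\|x\|^2=\sum_i c_i\,p_i(A_ix)^2.\tag{1}$$
Here $A_i:X\to E_i$ are countably many bounded operators, $p_i$ is a gauge on $E_i$, $c_i>0$, and $\sum_i c_i\sup_{\|x\|\le1}p_i(A_ix)^2<\infty$. Every norm has this form, with one term.

Fix $x_0\in C$ and $\lambda_m\to0$ in $(0,1)$. Banach's contraction principle gives points
$$z_m=(1-\lambda_m)Tz_m+\lambda_mx_0.$$
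They form an afps, which we call a *Browder sequence* from $x_0$.

For any afps $(w_n)$, the function $\tau(y)=\lim_n\|w_n-y\|$ is convex and satisfies $\tau(Tz_m)\le\tau(z_m)$. Since $z_m$ lies between $Tz_m$ and $x_0$, it follows that
$$\tau\big((1-t)z_m+tx_0\big)\ge\tau(z_m),\qquad 0\le t\le1.\tag{2}$$

**1.1 Proposition.** *Let $(z_m)$ be a Browder sequence and $(w_n)$ an afps. Suppose that $(A_i(w_n-z_m))$ is flat for $p_i$, for every $i$. Then for every $i$ and every $b\in E_i$,*
$$\lim_{m,n}p_i(A_iw_n-A_iz_m)\le\lim_np_i(A_iw_n-b).$$

**Proof.** Consider the convex functions
$$F_i(t)=\lim_{m,n}p_i\big(A_i(w_n-(1-t)z_m-tx_0)\big)^2.$$
By (2) and dominated convergence, $\sum_ic_iF_i'(0+)\ge0$. The argument of $p_i$ equals
$$(1-t)\Big(A_i(w_n-z_m)+\tfrac t{1-t}(b-A_ix_0)\Big)+t(A_iw_n-b).$$
Convexity of $p_i^2$ and flatness therefore give
$$F_i'(0+)\le\lim_np_i(A_iw_n-b)^2-F_i(0).$$
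Putting $b=A_iz_m$ and applying $\lim_m$ shows that every $F_i'(0+)\le0$. Hence all these derivatives vanish, and the last display is the assertion. ∎

**1.2 Proposition.** *Let $(y_j)$ and $(y_j')$ be afps and let $0<t<1$. There is an afps $(w_j)$ such that, for each $q=p_i\circ A_i$,*
$$q(w_j-y_j)=t\,q(y_j'-y_j)+o(1),\qquad q(y_j'-w_j)=(1-t)\,q(y_j'-y_j)+o(1).$$

**Proof.** Let $\varepsilon_j=\|Ty_j-y_j\|+\|Ty_j'-y_j'\|$, and choose $\lambda_j\to0$ in $(0,1)$ with $\varepsilon_j/\lambda_j\to0$. Put $x_j=(1-t)y_j+ty_j'$ and solve $w_j=(1-\lambda_j)Tw_j+\lambda_jx_j$. Then $(w_j)$ is an afps, and nonexpansiveness gives
$$\|w_j-y\|\le\|x_j-y\|+\varepsilon_j/\lambda_j\qquad\text{for }y\in\{y_j,y_j'\}.$$
Along any free ultrafilter, the limits of the components of $w_j-y_j$, $y_j'-w_j$ and $y_j'-y_j$ form nonnegative vectors $\alpha,\beta,\gamma$ in the $\ell_2$ space with weights $c_i$. They satisfy $\gamma\le\alpha+\beta$, $\|\alpha\|\le t\|\gamma\|$ and $\|\beta\|\le(1-t)\|\gamma\|$. This forces $\gamma=\alpha+\beta$, and then $\alpha=t\gamma$ by strict convexity. ∎

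Lin's weights supply flatness. Let $p=p^{(0)}\ge p^{(1)}\ge\cdots$ be gauges tending pointwise to $0$, and put
$$\hat p=\sup_{k\ge0}\gamma_kp^{(k)},\qquad\gamma_k=\tfrac{k+1}{k+2}.$$

**1.3 Lemma.** *Suppose that, for every $k$, $p-p^{(k)}$ has limit $0$ along a given bounded sequence or double sequence. Then so does $p-\hat p$. Such a double sequence is flat for $\hat p$.*

**Proof.** The first claim follows from $\gamma_kp^{(k)}\le\hat p\le p$. If $R=\lim_{m,n}p(v_{mn})>0$, then for every $k$,
$$\lim_{m,n}\hat p(v_{mn}+th)\le\max\{\gamma_k(R+tp(h)),\ R+tp^{(k)}(h)\}.$$
For small $t$ the second entry is the larger, and $p^{(k)}(h)\to0$. ∎

## 2. The exact range of the theorem of Dowling and Lennard

Let $f^*$ be the decreasing rearrangement of $|f|$. In this section $\|\cdot\|$ is an equivalent norm on $L_1[0,1]$ that is rearrangement invariant: $f^*\le g^*$ implies $\|f\|\le\|g\|$. Let $B^*\subset L_\infty$ be its dual ball, so that $\|f\|=\sup_{g\in B^*}\int f^*g^*$. Normalize so that $\sup_{g\in B^*}\|g\|_\infty=1$. For $s\ge0$ put
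$$\nu(h,s)=\sup_{g\in B^*}\Big(\int h^*g^*+s\|g\|_\infty\Big).$$
Then $\nu(h,0)=\|h\|\le\|h\|_1$ and $\nu(0,s)=s$. If $d_n\to0$ in measure and $\|d_n\|_1\to s'$, then
$$\nu(h+d_n,s)\to\nu(h,s+s').\tag{3}$$
The upper estimate is the triangle inequality. For the lower one, the mass of $d_n$ concentrates on sets of measure tending to $0$, so $\int_0^t(h+d_n)^*\to\int_0^th^*+s'$ for each $t>0$. Now write $g^*$ as a mixture of the functions $\chi_{[0,t)}$, $t>0$, with total mass $\|g\|_\infty$.

**2.1 Proposition.** *Suppose that $\|g\|_\infty<1$ for all $g\in B^*$. If $C$ is relatively compact in measure, then $T$ has a fixed point.*

**Proof.** Let $A$ be the set of pairs $(a,s)$ such that some afps $(y_n)$ tends to $a$ in measure with $\|y_n-a\|_1\to s$. By Fatou's lemma, every afps has a subsequence giving such a pair. A diagonal argument shows that $A$ is closed in $L_1\times\mathbf R$. It suffices to find a pair with $s=0$. Put
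$$\kappa=\inf_{\varepsilon>0}\sup\{\|g\|_1:g\in B^*,\ \|g\|_\infty>1-\varepsilon\}.$$

Suppose $\kappa=0$. Then $\nu(th,s)=s+o(t)$ for $s>0$. Indeed, for small $t$ only those $g$ with $\|g\|_\infty>1-\varepsilon$ matter, and $\int h^*g^*\le\int_0^{\|g\|_1}h^*$. Take a Browder sequence $(z_m)$ giving a pair $(a,s)$. By (3), $(z_n-z_m)$ is flat. Proposition 1.1 with $b=a$ gives $2s\le s$, so $s=0$.

Suppose $\kappa>0$. Chebyshev's inequality $\int h^*g^*\ge\|h\|_1\|g\|_1$ gives $\nu(h,s)\ge s+\kappa\|h\|_1$. Apply Ekeland's variational principle to the lower semicontinuous function $a\mapsto\inf\{s:(a,s)\in A\}$. We obtain $(a,s)\in A$ with
$$s'+\kappa\|a-a'\|_1\ge s\qquad\text{for all }(a',s')\in A.$$
Given $x\in C$, let $(a',s')$ come from a Browder sequence from $x$. By (2) with $t=1$, and (3),
$$\|a-x\|+s\ge\nu(a-x,s)\ge\nu(a-a',s+s')\ge2s.$$
Thus $\operatorname{dist}(a,C)\ge s$, and the Hahn–Banach theorem gives $g\in B^*$ with $\int g(x-a)\ge s$ for all $x\in C$. Evaluating along the afps that gives $(a,s)$, we get $s\|g\|_\infty\ge s$. Hence $s=0$. ∎

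**2.2 Theorem.** *For an equivalent rearrangement invariant norm on $L_1[0,1]$, the following are equivalent.*

(i) *Every nonreflexive subspace fails the FPP.*

(ii) *The supremum of $\|g\|_\infty$ over the dual unit ball is attained.*

*If (ii) holds, the fixed point free maps can be taken affine and strictly distance decreasing. If it fails, every nonreflexive subspace contains a nonreflexive subspace with the FPP.*

**Proof.** Let $Y$ be nonreflexive. The Kadec–Pełczyński argument [K-P], as used in [D-L], gives $v_n\in Y$ and disjointly supported $u_n$ with $\|u_n\|_1=1$ and $\|u_n-v_n\|_1\le\varepsilon_n:=4^{-n-1}$.

The sequence $(v_n)$ is equivalent to the unit vector basis of $\ell_1$. The tails $\sum_{n>k}t_nv_n$ tend to $0$ in measure uniformly for $\sum|t_n|\le1$. So bounded subsets of its closed span are relatively compact in measure. If (ii) fails, this span has the FPP by 2.1.

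Now let $g\in B^*$ have $\|g\|_\infty=1$. Passing to a subsequence, assume that $g^*(\theta_n)\ge1-\varepsilon_n$, where $\theta_n=\sum_{k\ge n}|\operatorname{supp}u_k|$. Rearranging each $u_n$ onto $(\theta_{n+1},\theta_n)$ and testing against $g^*$, we obtain
$$\sum(1-2\varepsilon_n)|t_n|\le\Big\|\sum t_nv_n\Big\|\le\sum(1+\varepsilon_n)|t_n|.$$
Put $x_n=\prod_{k<n}(1-3\varepsilon_k)\,v_n$. Since $(1-3\varepsilon_n)(1+\varepsilon_{n+1})<1-2\varepsilon_n$, the shift $\sum t_nx_n\mapsto\sum t_nx_{n+1}$ strictly decreases distances. It maps the closed bounded convex set $\{\sum t_nx_n:t_n\ge0,\ \sum t_n=1\}$ into itself without a fixed point. ∎

The usual norm satisfies (ii), so 2.2 contains the main theorem of [D-L].

## 3. A renorming of $L_1$ with the FPP

Let $\mu$ be any probability measure and fix $\delta>0$. Define
$$\Phi(u)=\sqrt{\delta^2+u^2}-\delta,\qquad I(f)=\int\Phi(f)\,d\mu,\qquad\|f\|_\Phi=\inf\{r>0:I(f/r)\le1\}.$$
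Since $|u|-\delta\le\Phi(u)\le|u|$,
$$\|f\|_\Phi\le\|f\|_1\le(1+\delta)\|f\|_\Phi.$$
The functional $I$ is even, convex and Lipschitz, and equals $1$ on the unit sphere. Also $\|f\|_\Phi\le\max\{1,I(f)\}$.

**3.1 Proposition.** *For every bounded sequence $(y_n)$ in $L_1(\mu)$, the double sequence $(y_n-y_m)$ is flat for $\|\cdot\|_\Phi$.*

**Proof.** Krivine and Maurey [K-M] proved that $\lim_m\lim_n\|f_m+g_n\|_1=\lim_n\lim_m\|f_m+g_n\|_1$ for bounded sequences in any $L_1$ space. The same interchange holds for $I$, because
$$\Phi(u)+\delta=\tfrac14\int_0^{2\pi}|\delta\cos\alpha+u\sin\alpha|\,d\alpha.$$
As $I$ is even, $\lim_{m,n}I(y_n-y_m+th)$ is therefore an even function of $t$.

Since $\Phi(u)$ is a concave function of $u^2$ vanishing at $0$,
$$\tfrac12\Phi(u+v)+\tfrac12\Phi(u-v)\le\Phi\big(\sqrt{u^2+v^2}\big)\le\Phi(u)+\Phi(v).$$
We may assume that $\lim_{m,n}\|y_n-y_m\|_\Phi=1$. These two facts give $\lim_{m,n}I(y_n-y_m+th)\le1+I(th)$, and hence the same bound for the norms. By dominated convergence, $I(th)=o(t)$. ∎

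**3.2 Proposition.** *Let $(y_n)$ be bounded in $L_1(\mu)$, and suppose that*
$$\lim_{m,n}\|y_n-y_m\|_\Phi\le\lim_n\|y_n-b\|_\Phi\qquad\text{for all }b\in L_1(\mu).$$
*Then $(y_n)$ converges in norm along $\mathcal U$.*

**Proof.** It suffices to show that the left side is $0$. If not, scale it to be $1$. Then $\Lambda(b)=\lim_nI(y_n-b)$ satisfies $\Lambda\ge1$ and $\lim_m\Lambda(y_m)=1$.

Given $\varepsilon,L>0$, strict convexity gives $c>0$ such that
$$\tfrac12\Phi(u)+\tfrac12\Phi(v)-\Phi\big(\tfrac{u+v}2\big)\ge c\qquad\text{if }|u|,|v|\le L\text{ and }|u-v|\ge\varepsilon.$$
Apply this to $y_n-y_l$ and $y_n-y_m$, integrate, and take $\lim_n$. With $K=\sup\|y_n\|_1$ we get
$$\mu\{|y_l-y_m|\ge\varepsilon\}\le\frac{4K}L+\frac1c\Big(\frac{\Lambda(y_l)+\Lambda(y_m)}2-1\Big).$$
So $(y_n)$ converges in measure along $\mathcal U$. Its limit $a$ is integrable by Fatou's lemma.

Put $s=\lim_n\|y_n-a\|_1$. The inequality
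$$\big|\Phi(u+v)-\Phi(u)-|v|\big|\le\min\{2|v|,\ 2|u|+\delta\},$$
with $u=a-b$ and $v=y_n-a$, shows that $\Lambda(b)=I(a-b)+s$ for every $b$. Hence $s=\Lambda(a)\ge1$, whereas $1=\lim_m\Lambda(y_m)=\Lambda(a)+s=2s$. This is a contradiction. ∎

**3.3 Theorem.** *For every $\delta>0$, the space $(L_1(\mu),\|\cdot\|_\Phi)$ has the FPP.*

**Proof.** Let $(z_m)$ be a Browder sequence. By 3.1 we may apply 1.1 with $w_n=z_n$. By 3.2, $(z_m)$ converges along $\mathcal U$, and its limit is a fixed point. ∎

## 4. A general renorming

Let $X$ be separable, and let $\Gamma$ be a countable subset of its dual ball with $\|x\|_X=\sup_{g\in\Gamma}|g(x)|$ for all $x$. Let $J:X\to L_1(\mu)$ be an operator and $\mathcal G$ a countable family of operators $X\to c_0$. Let $\Gamma'$ consist of $\Gamma$ and the coordinate functionals of the members of $\mathcal G$.

**4.1 Proposition.** *Suppose that every bounded sequence $(y_n)$ for which $(Jy_n)$ and all $(g(y_n))$, $g\in\Gamma'$, converge has one of the following properties.*

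(a) *There is $a\in X$ with $g(y_n)\to g(a)$ for all $g\in\Gamma$.*

(b) *For some $G\in\mathcal G$, the coordinatewise limit $\beta$ of $(Gy_n)$ has $\inf_k\beta_k>0$.*

*Then $X$ has an equivalent norm with the FPP.*

**Proof.** *The norm.* Enumerate $\Gamma$ and regard $X$ as a subspace of $\ell_\infty(\Gamma)$. Let $(x_i)$ be dense in $X$. Choose successively finer finite partitions of $\Gamma$ so that $x_1,\dots,x_k$ oscillate by at most $1/k$ on each cell of the $k$-th. On each such cell, let $P_kv$ be constant, equal to the value of $v$ at the first element of the cell.

Put $P_0=0$ and $Q_k=\mathrm{Id}-P_k$. Then $\|P_k\|\le1$, $P_kP_l=P_{\min(k,l)}$, and $X\subset Z:=\{v:P_kv\to v\}$. On $Z$ define the equivalent norms
$$|v|=\sup_{k<l}\|(P_l-P_k)v\|_\infty,\qquad N(v)=\sup_k\big(|P_kv|^2+|Q_kv|^2\big)^{1/2}.$$
We have $|v|\le N(v)\le\sqrt2\,|v|$, and all $P_k,Q_k$ have norm at most $1$ for both norms. Moreover,
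$$N(P_kv),\,N(Q_kv)\le\rho\quad\Longrightarrow\quad N(v)^2\le\max\{2\rho^2,\ 2\rho|v|\}.\tag{4}$$
To see this, let $l\le k$ and $c=|Q_lv|\le|v|$. Then $|(P_k-P_l)v|\ge(c-\rho)_+$, so
$$|P_lv|^2+c^2\le\rho^2-(c-\rho)_+^2+c^2\le\max\{2\rho^2,2\rho c\}.$$
The case $l\ge k$ is symmetric.

Form $\hat N$ from the gauges $N\circ Q_k$, as in section 1. For rational $\theta\in[0,1]$, form $\hat S_\theta$ from the gauges
$$S_\theta^{(k)}(v)=\sup_{k<i<l}(v_l-\theta v_i),\qquad v\in c_0,$$
and write $S_\theta=S_\theta^{(0)}$. We have
$$N(v)-N(Q_kv)\le N(P_kv),\qquad S_\theta(v)-S_\theta^{(k)}(v)\le2\max_{i\le k+1}|v_i|.$$
So Lemma 1.3 applies to bounded sequences and double sequences that are coordinatewise null. On these we may drop the hats in the limit.

Renorm $X$ by (1), with sufficiently small positive weights and the components
$$\hat N(x),\qquad\|Jx\|_\Phi,\qquad|g(x)|\ \ (g\in\Gamma'),\qquad\hat S_\theta(\pm Gx)\ \ (G\in\mathcal G,\ \theta\in\mathbf Q\cap[0,1]).$$
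Give the two signs equal weight. The result is an equivalent norm.

*Reduction to two cases.* Let $T$ be nonexpansive for this norm, with Browder sequence $(z_m)$. By 1.3 and 3.1, $(z_n-z_m)$ is flat in every component. By 1.1 and 3.2, $(Jz_n)$ converges along $\mathcal U$. Pass to a subsequence so that $(Jz_n)$ and all $(g(z_n))$, $g\in\Gamma'$, converge. Then $(z_n)$ satisfies (a) or (b).

Let $\mathcal A$ be the set of afps having the same limits as $(z_n)$ under $J$ and under each $g\in\Gamma'$. For $w\in\mathcal A$, the double sequence $(w_n-z_m)$ is flat in every component, so 1.1 applies. Also, 1.2 applied to two members of $\mathcal A$ yields a member of $\mathcal A$, because $\|J\cdot\|_\Phi$ and the $|g(\cdot)|$ are components.

*Case (a).* Translate so that $a=0$, and put $r=\lim_nN(z_n)$. If $r=0$, then $a$ is a fixed point. Suppose $r>0$.

Let $w\in\mathcal A$. For fixed $k$ we have $P_kw_n\to0$, and for fixed $m$ we have $Q_kz_m\to0$. Splitting $w_n-z_m$ by $P_k$ and $Q_k$, and using 1.1 with $b=0$, we find
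$$\max\Big\{r^2,\ \tfrac12r^2+\lim_n|w_n|^2\Big\}\le\lim_{m,n}N(w_n-z_m)^2\le\lim_nN(w_n)^2.\tag{5}$$
In particular $\lim_{m,n}N(z_n-z_m)=r$. Choose in turn $m_j,k_j,n_j\ge j$ with
$$N(z_{n_j}-z_{m_j})\to r,\qquad Q_{k_j}z_{m_j}\to0,\qquad P_{k_j}z_{n_j}\to0.$$
By 1.2 there is $w\in\mathcal A$ such that $N(w_j-z_{m_j})$ and $N(z_{n_j}-w_j)$ both tend to $r/2$. Hence $N(P_{k_j}w_j)$ and $N(Q_{k_j}w_j)$ are at most $r/2+o(1)$, and $\lim_jN(w_j)\le r$.

By (5), $\lim_jN(w_j)=r$. Then (4) gives $\lim_j|w_j|\ge r$, and (5) gives $\frac32r^2\le r^2$. This is a contradiction.

*Case (b).* We show that this case cannot occur. Put $\varepsilon=\inf_k\beta_k$ and $M=\sup_{x\in C}\|Gx\|_\infty$. For $w\in\mathcal A$ let
$$\sigma(w)=\inf_k\lim_n\sup_{l>k}(Gw_n)_l\ \in[\varepsilon,M].$$
For $k\ge1$ put $b_k=(\beta_1-\varepsilon,\dots,\beta_k-\varepsilon,0,0,\dots)$. For every $\theta$,
$$\sigma(w)\le\lim_{m,n}S_\theta(Gw_n-Gz_m)\le\inf_k\lim_nS_\theta(Gw_n-b_k).\tag{6}$$
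For the first inequality, take $i=1$ and large $l$ in the definition of $S_\theta$, and use $Gz_m\in c_0$. The second is 1.1. When $\theta=0$, the right side equals $\sigma(w)$.

Let $t=1-\varepsilon/(2M)$, and choose $y\in\mathcal A$ with $t\sigma(y)<\inf_{\mathcal A}\sigma$. Choose in turn $m_j,k_j,n_j\ge j$ with
$$S_0(Gy_{n_j}-Gz_{m_j})\to\sigma(y),\qquad\sup_{i>k_j}|(Gz_{m_j})_i|\to0,\qquad\min_{i\le k_j}(Gy_{n_j})_i\ge\varepsilon-\tfrac1j.$$
By 1.2 there is $w\in\mathcal A$ with
$$S_0(Gw_j-Gz_{m_j})\to t\sigma(y),\qquad S_0(Gy_{n_j}-Gw_j)\to(1-t)\sigma(y)\le\varepsilon/2.$$

Fix $k\ge1$. As $j\to\infty$, the coordinates of $Gw_j-b_k$ with index at most $k_j$ are therefore at least $\varepsilon/2-o(1)$. Those with larger index lie between $-M$ and $t\sigma(y)+o(1)$. Separating the pairs $i<l$ according as $i\le k_j$ or $i>k_j$, we get
$$\inf_k\lim_jS_\theta(Gw_j-b_k)\le\max\{\sigma(w)-\theta\varepsilon/2,\ t\sigma(y)+\theta M\}.$$
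For small rational $\theta>0$ this is less than $\sigma(w)$, contradicting (6). ∎

## 5. All separable Radon–Nikodým spaces can be renormed

The Radon–Nikodým property (RNP) is equivalent to dentability: every nonempty bounded set has slices of arbitrarily small diameter. The next lemma is a form of a theorem of Ghoussoub and Maurey [G-M]. We prove the form that we need.

**5.1 Lemma.** *Let $X$ be separable with the RNP, and let $\Gamma$ be as in section 4. There is a countable family $\mathcal G$ of operators $X\to c_0$ such that each $\xi\in X^{**}$ either agrees on $\Gamma$ with an element of $X$, or satisfies $\inf_k(G^{**}\xi)_k>0$ for some $G\in\mathcal G$.*

**Proof.** Write $d$ for norm distance. Call a weak-star compact convex set $K\subset X^{**}$ *remote* if it is empty or $d(K,X)>0$.

Let $F_k$ be increasing finite-dimensional subspaces with dense union in $X$. If $K\ne\emptyset$ and $d(K,X)>\eta>0$, separate $K$ from $F_k+\eta B_{X^{**}}$. This gives norm-one $g_k\in X^*$ vanishing on $F_k$, with $g_k\ge\eta$ on $K$. The operator $G=(g_k)$ serves for every $\xi\in K$.

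Since $X$ is closed in $\ell_\infty(\Gamma)$, it now suffices to prove the following for each closed ball $B$ of $X^{**}$ and each $\varepsilon>0$: outside countably many remote sets, each $\xi\in B$ is within $2\varepsilon$ of an element of $X$ uniformly on $\Gamma$.

Let $K$ be weak-star compact, convex and not remote, and put $D_\eta=\{y\in X:d(y,K)<\eta\}$. We claim that there are $x\in X$, a norm-one $f\in X^*$, $c\in\mathbf R$ and $\eta\in(0,\varepsilon)$ such that
$$f(x)-c>d(x,K),\qquad\|y-x\|\le\varepsilon\ \text{ whenever }y\in D_\eta\text{ and }f(y)\ge c-\eta.\tag{7}$$

Suppose first that $d(x,D_\eta)>d(x,K)$ for some $x$ and $\eta$. Separation gives $f$ and $c$ with $\sup f(D_\eta)<c<f(x)-d(x,K)$. After decreasing $\eta$, the second condition in (7) is vacuous.

Otherwise, from any point of $D_\eta$ we can move successively into $D_{\eta/2},D_{\eta/4},\dots$ by steps shorter than $\eta,\eta/2,\dots$. So each point of $D_\eta$ is within $2\eta$ of $K\cap X$. Choose a nonempty slice $K\cap X\cap\{f>c'\}$ of diameter less than $\varepsilon/2$, a point $x$ in it, and $c\in(c',f(x))$. Then (7) holds for small $\eta$.

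By (7), the countably many sets
$$\{\xi\in K:\xi(f)\ge c,\ \pm(\xi-x)(g)\ge2\varepsilon\},\qquad g\in\Gamma,$$
contain no point at distance less than $\eta$ from $X$, so they are remote. This deals with $K\setminus K'$, where $K'=K\cap\{f\le c\}$. Also $d(x,K')>d(x,K)$.

Starting with $B$, iterate $K\mapsto K'$ transfinitely, taking intersections at limit ordinals. The continuous functions $d(\cdot,K)$ on the separable space $X$ increase, and they change at every step. So the process reaches a remote set at a countable stage. ∎

**5.2 Theorem.** *A separable Banach space $X$ has an equivalent norm with the FPP in each of the following cases.*

(i) *$X$ has the RNP.*

(ii) *There is an injective operator $J:X\to L_1(\mu)$, with $\mu$ a probability measure, such that $J(B_X)$ is closed.*

(iii) *$X$ is a Banach lattice containing no isomorphic copy of $c_0$.*

**Proof.** For (i), use 4.1 with $J=0$ and $\mathcal G$ from 5.1. The hypothesis follows by applying 5.1 to a weak-star cluster point of $(y_n)$.

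For (ii), separation from $J(B_X)$ shows that $\Gamma$ can be chosen in the range of $J^*$. If $(y_n)$ is bounded and $(Jy_n)$ converges, the limit is $Ja$ for some $a\in X$. So (a) of 4.1 always holds.

For (iii), $X$ can be represented as an ideal of some $L_1(\mu)$ with continuous inclusion, and bounded increasing sequences in $X$ converge in norm [L-T, 1.b.14 and 1.c.4]. If $f_n\in B_X$ and $f_n\to f$ almost everywhere, then $\inf_{n\ge k}|f_n|$ increases to $|f|$, so $f\in B_X$. Thus (ii) applies. ∎

In particular, every separable dual space can be renormed to have the FPP. Examples are the Hardy space $H^1$, the trace class and the James tree space.

Separability cannot be dropped from (i) or (iii), since $\ell_1(\omega_1)$ fails the FPP in every equivalent norm [D-L-T]. We have not been able to decide whether every separable Banach space has an equivalent norm with the FPP.
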